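\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[The Calabi--Yau Equation on Almost K\"ahler Four-Manifolds]{Existence and Partial Regularity for the Calabi--Yau Equation on Almost K\"ahler Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Calabi--Yau equation on a closed almost K\"ahler four-manifold is a Monge--Amp\`ere equation with a nonlocal gradient term. With no assumption on curvature, Nijenhuis tensor or symmetry, we prove the $C^\infty$ estimates conjectured by Donaldson outside sets of arbitrarily small volume. If $b^+=1$, the equation has a unique weak solution for every normalized volume form, and this solution is a smooth compatible symplectic form outside a closed set of Hausdorff dimension less than four. Near any K\"ahler structure, the estimates hold on the whole manifold for all volume forms.
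\end{abstract}
\maketitle

\section{Introduction}

Let $(M,J,g)$ be a closed connected almost K\"ahler manifold of real dimension four. Thus $J$ is a $g$-orthogonal almost complex structure and $\omega:=g(J\cdot,\cdot)$ is closed. Given a smooth function $f>0$ with $\int_Mf^2\omega^2=\int_M\omega^2$, we look for a symplectic form $T$ compatible with $J$ such that
\begin{equation}\label{cy}
T^2=f^2\omega^2,\qquad [T]=[\omega]\in H^2(M,\mathbb R).
\end{equation}

If $J$ is integrable, then \eqref{cy} is solved by Yau \cite{Yau}. Several non-K\"ahler versions of his theorem are scalar equations for a form $\chi+\ddb\psi+W(d\psi)$, which need not be closed; see Tosatti \& Weinkove \cite{TW10}, Sz\'ekelyhidi, Tosatti \& Weinkove \cite{STW} and Chu, Tosatti \& Weinkove \cite{CTW}. Feng, Ge \& Zheng \cite{FGZ} treat such equations when $W$ has a special algebraic structure and a subsolution is given. They point to general gradient terms and to the existence of subsolutions as remaining difficulties.

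Both difficulties occur in \eqref{cy}. By \cite[\S2]{We} one can write $T=\omega+dd^c\psi+db$, where $b$ solves a first order elliptic system whose right side is linear in $d\psi$. So $W$ is a singular integral operator, and the maximum principle does not apply to $\psi$.

Donaldson \cite{Don} conjectured that solutions of \eqref{cy} satisfy a priori $C^\infty$ estimates, and that \eqref{cy} is always solvable if $b^+(M)=1$ (see \cite[\S2]{TWs}). His conjecture also allows a background form that only tames $J$. If the class of that form contains a solution, then it contains a compatible form, and we fix one as background.

Weinkove \cite{We} reduces the estimates to a $C^0$ bound for a potential. Tosatti, Weinkove \& Yau \cite{TWY} reduce them to an integral bound (see also \cite{TWa,GP}). The estimates are known if the Nijenhuis tensor is small in terms of $f$ \cite{We}, if a modified bisectional curvature is nonnegative \cite{TWY}, and for invariant data on some torus bundles (see \cite{FLSV}). The tamed-to-compatible conjecture, which was one of Donaldson's motivations, is proved in \cite{OAI}, but that theorem does not prescribe the volume form. To our knowledge, no regularity theorem for \eqref{cy} was available for general $J$ and $f$.

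\begin{defn}
A \emph{subsolution} of \eqref{cy} is a closed positive $(1,1)$ current $T\in[\omega]$ whose absolutely continuous part satisfies $T_{ac}^2\geq f^2\omega^2$ almost everywhere.
\end{defn}

Every smooth solution is a subsolution. By a uniform constant we mean one that depends only on $(M,J,g)$ and on bounds for finitely many derivatives of $\log f$.

\begin{thm}\label{main}
There are uniform constants $\alpha,C>0$ such that every subsolution $T$ of \eqref{cy} has the following properties.
\begin{enumerate}
\item $T$ has integrable coefficients, $T^2=f^2\omega^2$ almost everywhere, and
\[
\|T\|_{L^{1+\alpha}(M)}\leq C,\qquad \int_{B_r(x)}|T|\leq Cr^{2+\alpha}\quad\text{for all }x\in M,\ r>0.
\]
\item $T$ is a smooth symplectic form compatible with $J$ outside a closed set $Z$ of Hausdorff dimension at most $4-\alpha$.
\item For each $\ve>0$ there is an open set $U_\ve$ with $\mathrm{Vol}(M\setminus U_\ve)\leq\ve$ and
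\[
\|T\|_{C^k(U_\ve)}\leq C_{k,\ve},\qquad k=0,1,2,\dots,
\]
where the constants $C_{k,\ve}$ are uniform.
\end{enumerate}
Moreover, there is at most one subsolution.
\end{thm}

Let $h_J^-$ be the dimension of the space of closed $J$-anti-invariant two-forms. One always has $h_J^-\leq b^+(M)-1$.

\begin{thm}\label{exist}
Suppose that $b^+(M)=1$, or more generally that $h_J^-=b^+(M)-1$. Then for every $f$ there is a unique closed positive $(1,1)$ form $T\in[\omega]$ with $L^1$ coefficients that solves \eqref{cy} almost everywhere. It is a smooth compatible symplectic form on an open set of full measure, and it satisfies all the conclusions of Theorem \ref{main}.
\end{thm}

We do not prove that $Z$ is always empty, so these theorems fall short of Donaldson's full conjecture. We can remove the exceptional set near every K\"ahler surface.

\begin{thm}\label{near}
Every K\"ahler structure on $M$ has a $C^\infty$ neighborhood $\mathcal U$ in the space of almost K\"ahler structures with the following property. For each $(J,g)\in\mathcal U$ and every $f$, smooth solutions of \eqref{cy} satisfy uniform $C^k(M)$ estimates for all $k$. If $b^+(M)=1$, then \eqref{cy} has a smooth solution for every $f$.
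\end{thm}

Here $\mathcal U$ does not depend on $f$, in contrast with \cite{We}. Such a neighborhood is obtained for the Fubini--Study metric in \cite{TWY}.

There are two main new points. First, because of a cancellation, the nonlocal term $b$ is \emph{bounded}, even when $\psi$ is not (Theorem \ref{bbound}). Second, $T$ can be regularized at a variable scale in a way that preserves closedness and almost preserves the lower bound for $T^2$ (Proposition \ref{lyh} and Theorem \ref{second}).

The regularization adapts the Kiselman--Demailly transform \cite{Kis,Dem}, which is applied to K\"ahler Monge--Amp\`ere equations in \cite{DDG}. The inequality behind it is modeled on the Li--Yau--Hamilton inequality of Ni \& Tam \cite{NT}. Subsolutions are found by duality, in the manner of Sullivan \cite{Su} and Harvey \& Lawson \cite{HL}. The partial regularity follows the blow-up scheme of Evans \cite{Ev}, and uniqueness is a weak form of Donaldson's argument (see \cite[\S2]{TWs}).

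Section \ref{s2} contains preliminaries and the construction of subsolutions. Section \ref{s3} gives the two pointwise estimates for the regularization. We prove the integral estimates in Section \ref{s4}, Theorems \ref{main} and \ref{exist} in Section \ref{s5}, and Theorem \ref{near} in Section \ref{s6}.

\section{Preliminaries}\label{s2}

Except in Section \ref{s24}, $T$ denotes a subsolution. The letters $C,c,\alpha$ denote positive uniform constants which may change from line to line, with $\alpha\leq1$. Functions are identified with measures by means of the Riemannian volume.

\subsection{Forms and Currents}
For a one-form $a$ put $Ja=-a\circ J$, and put $d^c=Jd$ on functions. Then $a\wedge Ja\geq0$. For two-forms define $\xi\cdot\xi'$ by
\[
\xi\wedge\xi'=(\xi\cdot\xi')\,\omega^2,
\]
and normalize the norm so that $|\omega|=1$.

The $J$-invariant forms are $\Lambda^{1,1}=\mathbb R\omega\oplus\Lambda^-$, where $\Lambda^-$ denotes the anti-self-dual forms. The anti-invariant forms are self-dual and orthogonal to $\Lambda^{1,1}$. On $\Lambda^{1,1}$ the product is Lorentzian, and the semipositive forms fill the closed forward cone. Hence $\sqrt{S\cdot S}$ is superadditive on this cone. The set
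\[
\K_x:=\{S\in\Lambda_x^{1,1}:\ S\geq0,\ S\cdot S\geq f(x)^2\}
\]
is therefore convex and stable under adding semipositive forms. The reverse Cauchy--Schwarz inequality gives
\begin{equation}\label{rcs}
S\cdot S'\geq f(x)^2\quad\text{for }S,S'\in\K_x,\quad\text{with equality only if }S=S'.
\end{equation}

Let $u:=T\cdot\omega$. This is a measure with
\[
T=u\omega+T^-,\qquad |T^-|\leq u,\qquad u\geq f,\qquad \int u=\int 1=\int f^2.
\]
For a one-form $a$ put $|a|_T^2:=T\cdot(a\wedge Ja)$. Then $0\leq|a|_T^2\leq C|a|^2u$ and $2|T\cdot(a\wedge a')|\leq|a|_T^2+|a'|_T^2$. Since $dT=0$, for smooth functions $F,\chi$ and a smooth one-form $\beta$ we have
\begin{equation}\label{stokes}
\int\chi(F)\,T\cdot d(d^cF+\beta)=-\int\chi'(F)\big(|dF|_T^2+T\cdot(dF\wedge\beta)\big).
\end{equation}

\subsection{Monotonicity}
Fix a small radius $r_0<1/2$ depending only on $(M,J,g)$. Put $\theta(x,r):=r^{-2}u(B_r(x))$ for $r\leq r_0$, and $\theta(x,r):=\theta(x,r_0)$ for $r>r_0$.

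In normal coordinates $y=\exp_xz$, let $\partial,\bar\partial$ refer to the constant structure $J_x$, and let $\varrho=|z|^2$. Pulling $T$ back pointwise by an automorphism $I+O(|z|)$ that intertwines $J_x$ and $J$, we get a $J_x$-positive $(1,1)$ current $T'=T+O(|z|u)$. The next lemma is Lelong's classical monotonicity.

\begin{lem}\label{mono}
For $r'\leq r$ we have $\theta(x,r')\leq C\theta(x,r)\leq C$. The positive measure $\mathfrak m_x:=T'\wedge\ddb\log\varrho+|z|^{-1}u$ on the punctured ball satisfies $\mathfrak m_x(B_r)\leq C\theta(x,r)$ for $r\leq r_0$.
\end{lem}

\begin{proof}
The function $\phi(r)=r^{-2}\int_{B_r}T\wedge\ddb\varrho$ is comparable to $\theta(x,r)$. For almost all $r'<r\leq r_0$, Stokes' theorem gives
\begin{align*}
\phi(r)-\phi(r')&=\int_{B_r\setminus B_{r'}}T\wedge\ddb\log\varrho\\
&\geq\mathfrak m_x(B_r\setminus B_{r'})-C\int_{B_r\setminus B_{r'}}|z|^{-1}u .
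\end{align*}
The last integral is at most $r\theta(x,r)+\int_{r'}^r\theta(x,\rho)\,d\rho$. Gronwall's inequality gives the first claim, and letting $r'\to0$ gives the second.
\end{proof}

\subsection{Heat Regularization}
Let $\Delta=dd^*+d^*d$, and set
\[
T_\tau:=e^{-\tau\Delta}T,\qquad \lambda_\tau:=\tau e^{-\tau\Delta}u,\qquad a_\tau:=-2\tau\,d^*T_\tau .
\]
The forms $T_\tau$ are smooth and closed, and $2\tau\partial_\tau T_\tau=da_\tau$. They converge exponentially to the harmonic form $\omega$ as $\tau\to\infty$. Also $\lambda_\tau\geq c\tau$.

Fix $x$, and let $P:T_xM\to T_yM$ be radial Levi-Civita parallel transport. Put $G_\tau(z)=(4\pi\tau)^{-2}e^{-|z|^2/4\tau}$ and $\langle X\rangle:=\int_{B_{r_0}(x)}G_\tau X$. Let $\xi$ be a form with measure coefficients. The standard heat kernel expansion \cite[\S2.5]{BGV} gives, for $\tau\leq1$ and $k=0,1,2$,
\begin{equation}\label{heat}
\nabla^k(e^{-\tau\Delta}\xi)(x)=(-1)^k\int_{B_{r_0}(x)}D^kG_\tau(z)\otimes P^*\xi(y)+O\big(\tau^{1-k/2}\mathcal M_\tau\xi(x)\big),
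\end{equation}
where $\mathcal M_\tau\xi:=e^{-2\tau\Delta}|\xi|+\int_M|\xi|$. Here one uses that the leading coefficient of the expansion is $P^*+O(|z|^2)$ and has covariant derivative $O(|z|)$. We also have $\langle|z|^j|\xi|\rangle\leq C_j\tau^{j/2}\mathcal M_\tau\xi$ and $\tau\mathcal M_\tau T\leq C\lambda_{2\tau}$.

Since $u\geq f$, the expansion shows that $e^{-\tau\Delta}u$ is comparable to $\langle u\rangle$. Therefore
\begin{equation}\label{lam}
\lambda_\tau(x)\asymp\int_0^\infty p^3e^{-p^2/4}\,\theta(x,p\sqrt\tau)\,dp,\qquad 0<\tau\leq2 .
\end{equation}
By Lemma \ref{mono}, it follows that $\lambda_\tau\leq C\lambda_t\leq C$ for $\tau\leq t\leq2$, and that
\begin{equation}\label{lamlow}
\lambda_\tau\geq c\,\theta(x,\rho)\quad\text{on }B_\rho(x),\qquad\text{if }\rho\leq r_0/2,\ \ \rho^2\leq\tau\leq1 .
\end{equation}

Write $S=P^*T(y)$. Parallel transport preserves $\Lambda^-$, so
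\begin{equation}\label{Sexp}
S=u\,\omega+P^*T^-+u\,\nabla_z\omega+O(|z|^2u),
\end{equation}
where $P^*T^-\in\Lambda_x^-$ and $\nabla_z\omega$ is anti-invariant.

\begin{lem}\label{moments}
For $\tau\leq1$, with $\nu=\lambda_{2\tau}(x)$, we have at $x$
\begin{align*}
T_\tau&=\langle S\rangle+O(\nu),& a_\tau&=\langle\iota_zS\rangle+O(\sqrt\tau\,\nu),\\
-4\,d\lambda_\tau&=\langle\iota_{Jz}S\rangle+O(\sqrt\tau\,\nu),& 8\tau\partial_\tau\lambda_\tau&=\langle S(z,Jz)\rangle+O(\tau\nu).
\end{align*}
\end{lem}

\begin{proof}
The first two formulas are instances of \eqref{heat}. So are
\[
2\,d\lambda_\tau=\langle uz^\flat\rangle+O(\sqrt\tau\,\nu),\qquad 8\tau\partial_\tau\lambda_\tau=\langle(2|z|^2-8\tau)u\rangle+O(\tau\nu).
\]
Let $e_j$ be an orthonormal basis at $x$. By \eqref{heat}, the identities $dT_\tau=0$ and $\nabla_{e_j}dT_\tau=0$ read
\[
\langle z^\flat\wedge S\rangle=O(\sqrt\tau\,\nu),\qquad\langle(z_jz^\flat-2\tau e_j^\flat)\wedge S\rangle=O(\tau\nu).
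\]
Apply the contraction $\Lambda\phi=\frac12\sum_i\phi(e_i,Je_i,\cdot)$. It satisfies
\[
\Lambda(v^\flat\wedge S)=\iota_{Jv}S+2(S\cdot\omega)v^\flat,
\]
and $S\cdot\omega=u+O(|z|^2u)$ by \eqref{Sexp}. The first identity becomes
$\langle\iota_{Jz}S+2uz^\flat\rangle=O(\sqrt\tau\,\nu)$. The second, evaluated on $e_j$ and summed over $j$, becomes
$\langle-S(z,Jz)+(2|z|^2-8\tau)u\rangle=O(\tau\nu)$.
\end{proof}

\subsection{Existence of Subsolutions}\label{s24}

\begin{prop}\label{sub}
If $h_J^-=b^+(M)-1$, then \eqref{cy} has a subsolution.
\end{prop}

\begin{proof}
Let $X$ be the space of smooth $(1,1)$ forms with the $C^0$ norm, and let $V\subset X$ consist of the $(1,1)$ parts of smooth closed forms. For $S>0$ put $\Phi(S)=\int f\sqrt{S\cdot S}$.

Suppose that $S=\xi^{1,1}>0$ with $d\xi=0$. By hypothesis, $\omega$ and the closed anti-invariant forms span the self-dual harmonic forms. So we may change $\xi$, without changing $S$, to make its self-dual harmonic part a multiple of $\omega$. Then
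\[
\int S\cdot S\leq\int\xi\cdot\xi\leq\Big(\int S\cdot\omega\Big)^2\Big/\int1,
\]
and the Cauchy--Schwarz inequality gives $\Phi(S)\leq\int S\cdot\omega$.

Thus the open convex cone $\{(S,y):S>0,\ y<\Phi(S)\}\subset X\times\mathbb R$ misses the subspace $\{(S,\int S\cdot\omega):S\in V\}$. By the Hahn--Banach theorem, some continuous functional $T(S)-\mu y$ is positive on the cone and zero on the subspace. Since $\mu\int1=T(\omega)>0$, we may take $\mu=1$.

Now $T$ is a positive $(1,1)$ current that agrees with $\omega$ on all closed forms. Hence it is closed and lies in $[\omega]$. The inequality $T(S)\geq\Phi(S)$ extends to all $S\geq0$. Localizing it, we get at almost every point $T_{ac}\cdot S\geq f\sqrt{S\cdot S}$ for all $S\geq0$. Take $S=T_{ac}+\ve\omega$ and let $\ve\to0$. This gives $T_{ac}\cdot T_{ac}\geq f^2$; the case $T_{ac}\cdot T_{ac}=0$ is excluded, since $T_{ac}\cdot\omega\geq f$ and the two sides would then have orders $\ve$ and $\sqrt\ve$.
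\end{proof}

\section{Preliminary Estimates}\label{s3}

Define
\[
w_{s,t}:=2\int_s^t\lambda_\tau\frac{d\tau}{\tau},\qquad b_{s,t}:=\int_s^t(a_\tau-4d^c\lambda_\tau)\frac{d\tau}{2\tau},
\]
so that $T_t-T_s=d(d^cw_{s,t}+b_{s,t})$. In the K\"ahler case $b_{s,t}=0$. In general, each dyadic range of $\tau$ may contribute an amount of order $\lambda_{2\tau}$. The next theorem shows that these contributions do not accumulate.

\begin{thm}\label{bbound}
For $0<s\leq t$ we have $|b_{s,t}|\leq C\lambda_{2t}$ on $M$. In particular, for $s\leq1$ and $w_s:=w_{s,1}$, there is a smooth one-form $b_s$ with
\begin{equation}\label{pot}
\omega-T_s=d(d^cw_s+b_s),\qquad|b_s|\leq C .
\end{equation}
\end{thm}

\begin{proof}
The forms $a_\tau$ and $d\lambda_\tau$ decay exponentially for $\tau\geq1$. So it suffices to bound $b_{s,t}$ for $t\leq1$. Fix $x$ and a unit vector $X\in T_xM$, and put $q(z)=(\nabla_z\omega)(z,X)$. By Lemma \ref{moments} and \eqref{Sexp},
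\begin{align*}
(a_\tau-4d^c\lambda_\tau)(X)&=\langle S(z,X)-S(Jz,JX)\rangle+O(\sqrt\tau\lambda_{2\tau})\\
&=2\langle qu\rangle+O(\sqrt\tau\lambda_{2\tau}).
\end{align*}
Integrating in $\tau$, we obtain
\begin{equation}\label{bmain}
b_{s,t}(X)=\int q(z)\,\kappa(\varrho)\,u+O(\sqrt t\,\lambda_{2t}).
\end{equation}
Here $\kappa$ is $\int_s^tG_\tau\,d\tau/\tau$ times a fixed radial cutoff supported in $B_{r_0}$. It is bounded for fixed $s$, and $0\leq\kappa\leq C\varrho^{-2}e^{-\varrho/5t}$.

Every almost K\"ahler manifold satisfies $(\nabla_{JY}\omega)(JY',\cdot)=-(\nabla_Y\omega)(Y',\cdot)$. Hence $q(Jz)=-q(z)$, so $q$ is the real part of a holomorphic quadratic form $Q$. Put
\[
m(\varrho)=-\int_\varrho^\infty\kappa,\qquad\phi=-\sqrt{-1}\,Q\,m(\varrho)\,\partial\log\varrho .
\]
Since $\bar\partial Q=0$, the $(1,1)$ part of $d\phi$ with respect to $J_x$ is
\begin{equation}\label{dphi}
\bar\partial\phi=Q\kappa\,\ddb\varrho+Q\,(m-\varrho\kappa)\,\ddb\log\varrho .
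\end{equation}
Moreover $|Q(m-\varrho\kappa)|+\varrho|d\phi|\leq C|\nabla\omega|(x)\,e^{-\varrho/5t}$.

The form $\phi$ is compactly supported, Lipschitz, smooth away from $0$, and zero at $0$. Since $u$ has no atoms, $\int T\wedge d\phi=0$. Replace $T$ by $T'+O(|z|u)$ and use \eqref{dphi}. The measure $T'\wedge\ddb\varrho$ is a fixed multiple of $u+O(|z|u)$, so
\begin{equation}\label{cancel}
\Big|\int Q\kappa\,u\Big|\leq C|\nabla\omega|(x)\int e^{-\varrho/5t}\,\mathfrak m_x .
\end{equation}
By Lemma \ref{mono} and \eqref{lam}, the last integral is at most
\[
C\int_0^\infty p\,e^{-p^2/5}\theta(x,p\sqrt t)\,dp\leq C\lambda_{2t}(x).\qedhere
\]
\end{proof}

For a covector $\eta$ at $x$, define
\[
\Xi_\tau(\eta):=T_\tau+\eta\wedge a_\tau+4\,(d\lambda_\tau+2\tau\partial_\tau\lambda_\tau\,\eta)\wedge J\eta .
\]

\begin{prop}\label{lyh}
There is a uniform $C_0$ such that, for all $\tau>0$ and $\eta\in T_x^*M$,
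\[
\Xi_\tau(\eta)^{1,1}+C_0\lambda_{2\tau}\,(\omega+\tau\,\eta\wedge J\eta)\in\K_x .
\]
In particular, $T_\tau^{1,1}+C_0\lambda_{2\tau}\omega\in\K_x$.
\end{prop}

\begin{proof}
For $\tau\geq1$ this follows from $|T_\tau|+|a_\tau|+|d\lambda_\tau|+|\partial_\tau\lambda_\tau|\leq C$ and $\lambda_{2\tau}\geq c\tau$. Let $\tau\leq1$, and write $E=\lambda_{2\tau}(\omega+\tau\eta\wedge J\eta)$.

The map $L(X)=X+\eta(X)z+(J\eta)(X)Jz$ is complex linear. Its determinant is $1+\eta^{\mathbb C}(z)$, where $\eta^{\mathbb C}=\eta+\sqrt{-1}J\eta$. Also
\[
L^*S=S+\eta\wedge\iota_zS+J\eta\wedge\iota_{Jz}S+S(z,Jz)\,\eta\wedge J\eta .
\]
Lemma \ref{moments} and the Cauchy--Schwarz inequality give $\Xi_\tau(\eta)^{1,1}\geq\langle L^*S^{1,1}\rangle-CE$.

Split $P=P'+P''$ into its complex linear and antilinear parts. Then $P''=O(|z|)$. Since $P$ is an isometry, $|\det P'|=1+O(|z|^2)$. The cross terms in $P^*T$ are anti-invariant, so
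\begin{equation}\label{Pprime}
S^{1,1}=P'^*T+P''^*T=P'^*T+O(|z|^2u).
\end{equation}
As $L^*\omega\leq2\omega+2|z|^2\eta\wedge J\eta$, we get
\[
\Xi_\tau(\eta)^{1,1}\geq N-CE,\qquad N:=\langle(P'L)^*T\rangle\geq0 .
\]

By superadditivity, after discarding the singular part of $T$,
\[
\sqrt{N\cdot N}\geq\big\langle f(y)\,|\det P'|\,|1+\eta^{\mathbb C}(z)|\big\rangle .
\]
Choose a complex linear function $l$ with $\mathrm{Re}\,l=d\log f(x)$. The product of $f(y)|\det P'|$ and the volume density is at least $f(x)|e^{l(z)}|e^{-C|z|^2}$. The function $|e^{l}(1+\eta^{\mathbb C})|$ is subharmonic, so its spherical means are at least $1$. Hence $\sqrt{N\cdot N}\geq f(x)-C\tau$, independently of $\eta$. Thus $N+C\tau\omega\in\K_x$, and we conclude because $\tau\omega\leq CE$.
\end{proof}

\section{Second Order Integral Estimates}\label{s4}

We first show that the self-intersection of $T$ loses no mass.

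\begin{lem}\label{noloss}
As $s\to0$, the measure $T\cdot T_s$ converges to $f^2$ in total variation.
\end{lem}

\begin{proof}
By Proposition \ref{lyh} and \eqref{rcs},
\begin{equation}\label{Ds}
T\cdot T_s-f^2+C_0\lambda_{2s}u\geq0 .
\end{equation}
Since $\int T\cdot T_s=\int f^2$, it suffices to show that $\int\lambda_{2s}u\to0$. The functions $w_s$ increase to a limit $w_0$, which is integrable and so finite almost everywhere. Where $w_0<\infty$, the inequality $\lambda_\tau\leq C\lambda_t$ for $\tau\leq t$ forces $\lambda_s\to0$. By bounded convergence, it remains to prove that $u(\{w_0=\infty\})=0$.

Let $\chi_k$ be a smooth nonincreasing function, equal to $1$ on $[0,k]$ and to $0$ on $[2k,\infty)$, with $|\chi_k'|\leq2/k$. By \eqref{stokes} and \eqref{pot},
\[
\int\chi_k(w_s)(u-T\cdot T_s)\geq-\int|\chi_k'(w_s)|\,|b_s|_T^2\geq-C/k .
\]
Use \eqref{Ds} and let $s\to0$. Since $\chi_k(w_s)\lambda_{2s}\to0$ at every point, we get $\int\chi_k(w_0)u\geq\int\chi_k(w_0)f^2-C/k$. Letting $k\to\infty$ gives $u(\{w_0<\infty\})\geq\int f^2=u(M)$.
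\end{proof}

The next lemma takes the place of the maximum principle.

\begin{lem}\label{cap}
Let $B\geq1$. For small $s>0$, let $F_s$ be smooth functions and $\beta_s$ smooth one-forms with
\[
|\beta_s|\leq B,\qquad\int e^{F_s/B}\leq B,\qquad T\cdot d(d^cF_s+\beta_s)\geq u-B-\mathcal E_s,
\]
where the $\mathcal E_s$ are positive measures whose mass tends to $0$. Suppose that $F_s\geq k$ on a Borel set $U$ for all small $s$. Then $u(U)\leq Ce^{-\alpha k}$. If $B_\rho(x)\subset U$ and $\rho\leq r_0/2$, then also
\[
\theta(x,\rho)^2\leq C|\log\rho|\,e^{-\alpha k}.
\]
Here $C$ and $\alpha$ depend in addition on $B$.
\end{lem}

\begin{proof}
Take $\chi(y)=(1+e^{\alpha(k-y)})^{-1}$ in \eqref{stokes}, and put $h=\chi(F_s)$. This gives
\[
\frac12\int\chi'(F_s)|dF_s|_T^2+\int hu\leq B\int h+CB^2\int\chi'(F_s)\,u+o(1).
\]
We have $0\leq\chi'\leq\alpha\chi\leq1$ and $h\leq e^{\alpha(F_s-k)}$. If $\alpha$ is small in terms of $B$, the last integral is absorbed on the left. So for small $s$
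\begin{equation}\label{energy}
\int\big(|dh|_T^2+hu\big)\leq Ce^{-\alpha k}.
\end{equation}
Since $h\geq1/2$ on $U$, the first claim follows.

Let $R$ be a smooth function, equal to $|z|^2+\rho^2$ on $B_{r_0/2}(x)$ and uniformly positive with uniformly bounded derivatives elsewhere. Computing with $J_x$ and $T'$, we find
\[
T\cdot dd^c\log R\geq c\rho^{-2}\mathbf 1_{B_\rho(x)}\,u-CR^{-1/2}u,\qquad|d\log R|_T^2\leq CR^{-1}u .
\]
Multiply the first inequality by $h$, integrate by parts and apply the Cauchy--Schwarz inequality. The result is
\[
\theta(x,\rho)^2\leq C\int R^{-1}u\ \int\big(|dh|_T^2+hu\big).
\]
Lemma \ref{mono} gives $\int R^{-1}u\leq C|\log\rho|$, and \eqref{energy} completes the proof.
\end{proof}

\begin{thm}\label{second}
The measure $u$ is absolutely continuous. For all $K\geq1$, $x\in M$ and $\rho>0$,
\[
\int_{\{u>K\}}u\leq CK^{-\alpha},\qquad\theta(x,\rho)\leq C\rho^\alpha .
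\]
\end{thm}

\begin{proof}
\textbf{Step 1:} the densities tend to zero. We have $w_s\leq w_{0,e^{-k}}+Ck$ and $\int w_{0,e^{-k}}\leq Ce^{-k}$. So $\mathrm{Vol}\{w_s>Ck+1\}\leq Ce^{-k}$, and $\int e^{w_s/B}\leq B$ for a uniform $B$. By \eqref{pot},
\begin{equation}\label{weq}
T\cdot d(d^cw_s+b_s)\geq u-f^2-|T\cdot T_s-f^2| .
\end{equation}
By Lemma \ref{noloss}, we may therefore apply Lemma \ref{cap} to $w_s$. For $s\leq\rho^2$, \eqref{lamlow} gives $w_s\geq c\,\theta(x,\rho)|\log\rho|$ on $B_\rho(x)$. Hence $\theta(x,\rho)^2\leq C|\log\rho|\,\rho^{c\theta(x,\rho)}$. It follows that $\theta(x,\rho)\to0$ as $\rho\to0$. By \eqref{lam}, $\lambda_\tau\to0$ everywhere as $\tau\to0$.

\textbf{Step 2:} regularization at a variable scale. To compare the times $t$ and $2t$, we average over scales. For any family $X_\tau$ put
\[
\bar X_t:=\tfrac{31}{32}\sum_{j\geq0}32^{-j}X_{2^jt},\qquad\text{so that}\quad\bar\lambda_{2t}\leq32\,\bar\lambda_t .
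\]
For $t\leq1$ we have
\[
\sum_j32^{-j}\,2^jt\,\lambda_{2^{j+1}t}\leq C\sqrt t\,\bar\lambda_t .
\]
This is clear for the terms with $2^j\leq t^{-1/2}$. Since $\lambda_\tau\leq C(1+\tau)$, the other terms sum to at most $Ct^{3/2}$, and $\bar\lambda_t\geq ct$. Proposition \ref{lyh} and the convexity of $\K_x$ now give a uniform $C_1>0$ with
\begin{equation}\label{lyhbar}
\bar\Xi_t(\eta)^{1,1}+C_1\bar\lambda_t\,(\omega+\sqrt t\,\eta\wedge J\eta)\in\K_x,\qquad t\leq1 .
\end{equation}

Letting $\eta\to\infty$ shows that $8t\partial_t\bar\lambda_t+C_1\sqrt t\,\bar\lambda_t\geq0$. So $e^{C_1\sqrt t}\bar\lambda_t(x)$ has positive $t$-derivative on $(0,1]$. It tends to $0$ as $t\to0$ by Step 1, and at $t=1$ it exceeds a uniform $\delta_0\in(0,1)$. For $0<\delta\leq\delta_0$, the equation
\[
\bar\lambda_{t(x)}(x)=\delta\,e^{-C_1\sqrt{t(x)}}
\]
therefore defines a smooth function $t:M\to(0,1)$.

Take $\eta=dt/(2t)$, and let $d_x$ denote differentiation at fixed time. Differentiating the equation gives $d_x\bar\lambda_t+2t\partial_t\bar\lambda_t\,\eta=-C_1\sqrt t\,\bar\lambda_t\,\eta$. Put $R:=\bar T_t+\eta\wedge\bar a_t$, evaluated at $t=t(x)$. Then $\bar\Xi_t(\eta)=R-4C_1\sqrt t\,\bar\lambda_t\,\eta\wedge J\eta$, and \eqref{lyhbar} implies
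\begin{equation}\label{R}
R^{1,1}+C_1\delta\,\omega\in\K_x\qquad\text{for all }x\in M .
\end{equation}

\textbf{Step 3:} the test function. For $s\leq\min_Mt$, define
\[
F^0_s(x):=\min_{0<t'\leq1}\Big\{\frac{\bar w_{s,t'}(x)}{\delta}+2\int_{t'}^\delta e^{-C_1\sqrt\tau}\frac{d\tau}\tau\Big\},\qquad\beta^0_s:=\frac{\bar b_{s,t(x)}}{\delta},
\]
where the bar acts on the second index. The minimum is attained exactly at $t'=t(x)$. Thus $F_s^0$ is smooth, $\delta\,dF_s^0=d_x\bar w_{s,t}$, and
\[
\delta\,d(d^cF_s^0+\beta_s^0)=\bar T_t-T_s+dt\wedge\frac{\bar a_t}{2t}=R-T_s .
\]
By \eqref{R} and \eqref{rcs},
\[
T\cdot d(d^cF_s^0+\beta_s^0)\geq-C_1u-\delta^{-1}|T\cdot T_s-f^2| .
\]
Theorem \ref{bbound} gives $|\beta_s^0|\leq C\bar\lambda_{2t}/\delta\leq C$. Choose $t'=\delta e^{-k}$ in the minimum and use $\int\bar w_{0,t'}\leq Ct'$. This shows that $\mathrm{Vol}\{F_s^0>2k+1\}\leq Ce^{-k}$.

In view of \eqref{weq} and Lemma \ref{noloss}, for each fixed $\delta$ the pair
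\[
F_s=F_s^0+(C_1+1)w_s,\qquad\beta_s=\beta_s^0+(C_1+1)b_s
\]
satisfies the hypotheses of Lemma \ref{cap}, with $B$ independent of $\delta$.

\textbf{Step 4:} conclusion. Let $\tau\leq1$ and $U=\{\lambda_\tau\geq2\delta\}$. On $U$ we have $t(x)\leq\tau$, and hence $F_s\geq2\log(\delta/\tau)-C$.

First take $\delta=K\tau/2$ with $\tau$ small. Lemma \ref{cap} gives
\[
u(\{e^{-\tau\Delta}u\geq K\})\leq CK^{-\alpha}.
\]
As $\tau\to0$, the function $e^{-\tau\Delta}u$ tends to $u_{ac}$ almost everywhere. It tends to $\infty$ almost everywhere with respect to the singular part $u_{sing}$. By Fatou's lemma, $u_{sing}(M)+\int_{\{u_{ac}>K\}}u_{ac}\leq CK^{-\alpha}$ for every $K$. This proves absolute continuity and the first estimate.

Next let $\rho\leq r_0/2$, $\tau=\rho^2$ and $\delta=c\,\theta(x,\rho)$ with $c$ small. Then $\delta\leq\delta_0$, and $B_\rho(x)\subset U$ by \eqref{lamlow}. Lemma \ref{cap} gives $\theta(x,\rho)^{2+\alpha}\leq C|\log\rho|\,\rho^{2\alpha}$, which implies the second estimate.
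\end{proof}

From now on, forms at nearby points are compared in a coordinate chart. At distance $r$, a change of chart or parallel transport alters the comparison by $O(ru)$.

\begin{cor}\label{besov}
We have $T\cdot T=f^2$ almost everywhere, and $T$ is the only subsolution. Moreover, for a uniform $\gamma>0$ and all small $r$,
\begin{equation}\label{bes}
\int_M\fint_{B_r(x)}|T(y)-T(x)|\,dy\,dx\leq Cr^\gamma .
\end{equation}
\end{cor}

\begin{proof}
By Theorem \ref{second} and \eqref{lam}, $\lambda_\tau\leq C\tau^{\alpha/2}$ for $\tau\leq2$. Let $\tilde T$ be any subsolution, possibly $T$ itself. It also has integrable coefficients. The function $\tilde T\cdot(T_\tau+C_0\lambda_{2\tau}\omega)-f^2$ is nonnegative, and its integral is $O(\tau^{\alpha/2})$. Fatou's lemma gives $\tilde T\cdot T=f^2$ almost everywhere, and $\tilde T=T$ by \eqref{rcs}.

Now let $\tau=r^2$ and $S'=P'^*T(y)$, and put $f'=\sqrt{S'\cdot S'}=f(x)+O(|z|)$. By Lemma \ref{moments}, \eqref{Pprime} and $\int T\cdot T_\tau=\int f^2$,
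\[
\int_M\big\langle T(x)\cdot S'-f(x)f'\big\rangle\,dx\leq Cr^\alpha .
\]
The quantity in brackets is $f(x)f'(\cosh D-1)$, where $D$ is the distance between $T(x)/f(x)$ and $S'/f'$ on the unit hyperboloid. If $u(x),u(y)\leq K$, then $|T(y)-T(x)|\leq CK(D+|z|)$. So these pairs contribute at most $CKr^{\alpha/2}$ to \eqref{bes}. The remaining pairs contribute at most $C\int_{\{u>K\}}u\leq CK^{-\alpha}$. Take $K=r^{-\alpha/4}$.
\end{proof}

\section{Higher Order Estimates}\label{s5}

Let $\mathcal H_x=\{A\in\K_x:A\cdot A=f(x)^2\}$. We extend $A\in\mathcal H_x$ to a closed form with constant coefficients in normal coordinates at $x$. Put $e(\xi)=\min(|\xi|,|\xi|^2)$ and
\[
E(x,r,A):=\fint_{B_r(x)}e(T-A).
\]
If $|A|\leq K$ and $\xi=T-A$, then almost everywhere on $B_r(x)$
\begin{equation}\label{alg}
|2A\cdot\xi+\xi\cdot\xi|\leq C_Kr,\qquad e(\xi)\leq C_K(-\xi\cdot\xi+C_Kru).
\end{equation}
The first inequality holds because $T\cdot T-A\cdot A=O(r)$. For the second, at a point $y$ choose $\tilde A\in\mathcal H_y$ with $\tilde A=A+O(r)$. Then $-\xi\cdot\xi=2(\tilde A\cdot T-f^2)+O(ru)$. Since $u=(f^2+|T^-|^2)^{1/2}$, the expression $\tilde A\cdot T-f^2$ is a convex function of $T^-$ with a nondegenerate minimum $0$ at $\tilde A^-$. So it is at least $c_K\,e(T-\tilde A)$.

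\begin{lem}\label{decay}
For each $K$ there are $\vartheta\in(0,1/4)$ and $C_K,r_K>0$ with the following property. Suppose that
\[
r\leq r_K,\qquad|A|\leq K,\qquad r^{1/4}\leq\ve\leq|\log r|^{-3},\qquad E(x,r,A)\leq\ve^2 .
\]
Then there is $A'\in\mathcal H_x$ with $|A'-A|\leq C_K\ve$ and $E(x,\vartheta r,A')\leq\vartheta^{1/2}\ve^2$.
\end{lem}

\begin{proof}
In this proof, constants may depend on $K$. Consider any sequence of data $(f,T,x,r,A,\ve)$ that satisfy the hypotheses, with uniform bounds on $\log f$ and with $r\to0$. It suffices to obtain the conclusion along a subsequence, with $\vartheta$ and $C_K$ independent of the sequence.

Multiply $g$, $T$ and $A$ by $r^{-2}$, and use unitary normal coordinates at $x$. Then $B_r(x)$ becomes $B_1\subset\mathbb C^2$, and $(g,J)$ is within $O(r)$ of the flat structure in every $C^k$ norm. We work in these units.

Split $\xi=T-A=\xi'+\xi''$, where $\xi''=\xi\mathbf 1_{\{|\xi|>1\}}$. Then $\|\xi'\|_{L^2}\leq C\ve$ and $\|\xi''\|_{L^1}\leq C\ve^2$. Along a subsequence, $A\to A_\infty$ and $\xi'/\ve\rightharpoonup h$ in $L^2(B_1)$.

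The form $h$ is closed. Since $r=o(\ve^2)$, it is of type $(1,1)$, and $A_\infty\wedge h=0$ by \eqref{alg}. So $h$ is anti-self-dual and harmonic for the flat metric of $A_\infty$. In particular, $\|h\|_{C^1(B_{1/2})}\leq C$. We claim that
\begin{equation}\label{claim}
\ve^{-2}\int\chi\,\xi\wedge\xi\to\int\chi\,h\wedge h\qquad\text{for all }\chi\in C_c^\infty(B_{1/2}).
\end{equation}

\textbf{Step 1:} the potential is uniformly small. Let $u_0=(A\cdot\omega)(x)$. Let $v$ be $u-u_0$ times a fixed cutoff, supported in $B_1$ and equal to $1$ on $B_{3/4}$. Then $|v|\leq C(|\xi|+r)$ and $\|v\|_{L^1}\leq C\ve$. For $y\in B_{1/2}$ put
\[
V(y)=\int|v(z)|\,|y-z|^{-2}dz .
\]
The region $|y-z|\geq\ve^{1/4}$ contributes at most $C\ve^{1/2}$. The rescaled density $\rho^{-2}u(B_\rho(y))$ is at most $C\ve^{1/2}$ at $\rho=\ve^{1/4}$. By Lemma \ref{mono}, the same holds for all smaller $\rho$. By Theorem \ref{second}, this density is also at most $Cr^{-2}\rho^\alpha$, and we use this bound for $\rho\leq r^{3/\alpha}$. Integrating in $d\rho/\rho$ gives
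\begin{equation}\label{V}
\sup_{B_{1/2}}V\leq C\ve^{1/2}|\log r|+Cr\to0 .
\end{equation}

\textbf{Step 2:} a local decomposition. For $0\leq s\leq1$ put
\[
\phi_s=2\int_s^1e^{-\tau\Delta}d^cv\,d\tau,\qquad\psi_s=2\int_s^1e^{-\tau\Delta}v\,d\tau .
\]
Since $d^cv=-d^*(v\omega)$, formula \eqref{heat} gives $|e^{-\tau\Delta}d^cv-d^ce^{-\tau\Delta}v|\leq C\mathcal M_\tau v$ in the original metric. After rescaling we obtain
\[
|\psi_s|\leq CV\ \text{ and }\ |\phi_s-d^c\psi_s|\leq CrV\ \text{ on }B_{1/2},\qquad\|d\psi_s\|_{L^1}+\|\phi_s\|_{L^1}\leq C\ve .
\]

As $T$ is closed, $d^*T=2d^*(u\omega)=-2d^cu$. Therefore $H:=\xi+d\phi_0$ satisfies
\[
\Delta H=-\Delta A-2d\,e^{-\Delta}d^cv\qquad\text{on }B_{3/4}.
\]
The right side is $O(\ve)$ in every $C^k$ norm, and $H$ is $O(\ve)$ as a distribution of order one. Interior elliptic estimates give $\|H\|_{C^1(B_{1/2})}\leq C\ve$. Furthermore,
\[
T_s-A+d\phi_s-H=2d\int_0^se^{-\tau\Delta}d^c(u-u_0-v)\,d\tau,
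\]
which tends to $0$ uniformly on $B_{1/2}$ as $s\to0$.

By Lemma \ref{noloss}, $\int\chi\,\xi\wedge\xi=\lim_{s\to0}\int\chi\,(T_s-A)\wedge\xi$. We substitute $H-d\phi_s$ for $T_s-A$ and integrate by parts. The form $d\chi\wedge d^c\psi_s-d\psi_s\wedge d^c\chi$ is anti-invariant, and the anti-invariant part of $\xi$ is $O(r)$. So a second integration by parts gives
\begin{equation}\label{ibp}
\int\chi\,\xi\wedge\xi=\int(\chi H-\psi_0\,dd^c\chi)\wedge\xi+O(r\ve).
\end{equation}

\textbf{Step 3:} passage to the limit. Split $v=v'+v''$ with $v''=v\mathbf 1_{\{|\xi|>1\}}$, and split $\psi_0=\psi'+\psi''$ accordingly. The kernel defining $\psi_0$ is $O(|y-z|^{-2})$, with gradient $O(|y-z|^{-3})$. So $\psi'/\ve$ is bounded in $W^{1,2}(B_{1/2})$, and $\|\psi''\|_{L^{3/2}(B_{1/2})}\leq C\ve^2$. As $\psi''$ is bounded by \eqref{V}, we get $\|\psi''\|_{L^2(B_{1/2})}^2\leq C\ve^3$.

Along a subsequence, therefore, $\psi_0/\ve\to\psi_\infty$ in $L^2(B_{1/2})$ and $H/\ve\to H_\infty$ uniformly. Moreover $h=H_\infty-dd^c\psi_\infty$. By \eqref{V}, the contribution of $\xi''$ to the right side of \eqref{ibp} is $o(\ve^2)$. So the limit in \eqref{claim} equals $\int(\chi H_\infty-\psi_\infty dd^c\chi)\wedge h$. Since $h$ is a smooth closed $(1,1)$ form, this is $\int\chi\,h\wedge h$, which proves \eqref{claim}.

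Finally, $A_\infty\wedge h(0)=0$, so there is $A'\in\mathcal H_x$ with $A'=A+\ve h(0)+o(\ve)$. By \eqref{claim},
\[
\ve^{-2}\int\chi\,(T-A')^2\to\int\chi\,(h-h(0))^2 .
\]
Choose $0\leq\chi\leq1$, equal to $1$ on $B_\vartheta$ and supported in $B_{2\vartheta}$. Then \eqref{alg} gives $E(x,\vartheta r,A')\leq(C\vartheta^2+o(1))\ve^2$, with $C$ independent of $\vartheta$. Fix $\vartheta$ so that $C\vartheta^2<\vartheta^{1/2}$.
\end{proof}

\begin{prop}\label{epsreg}
For each $K$ there is $r_K'>0$ with the following property. Suppose that $r\leq r_K'$ and
\[
\fint_{B_r(x)}|T-A|\leq|\log r|^{-7}
\]
for some form $A$ with constant coefficients and $|A|\leq K$. Then $T$ is smooth on $B_{r/4}(x)$. Its $C^k$ norms there are bounded in terms of $k$, $K$, $r$ and uniform constants.
\end{prop}

\begin{proof}
Some value of $T$ in $B_r(x)$ lies within $|\log r|^{-7}$ of $A$. So for small $r$ and every $y\in B_{r/2}(x)$, there is $A_y\in\mathcal H_y$ with $|A_y|\leq K+1$ and $E(y,r/2,A_y)\leq\ve^2$, where $\ve=|\log(r/2)|^{-3}$.

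Apply Lemma \ref{decay} repeatedly, with $K+2$ in place of $K$, at the radii $r_j=\vartheta^jr/2$ and with $\ve_j=\vartheta^{j/4}\ve$. For small $r$, the conditions $r_j^{1/4}\leq\ve_j\leq|\log r_j|^{-3}$ persist, and the forms $A_y$ move by a total of less than $1$. Hence the mean oscillation of $T$ on $B_\rho(y)$ is at most $C_K(\rho/r)^{1/4}$. By Campanato's criterion, $T$ is bounded in $C^{1/4}(B_{r/3}(x))$.

The rest is standard. The unknown $\zeta=T^-$ solves the divergence form system
\[
d\big((f^2+|\zeta|^2)^{1/2}\omega+\zeta\big)=0 .
\]
Its linearization has injective symbol. Indeed, a variation $\dot T$ satisfies $T\cdot\dot T=0$, so $\dot T\cdot\dot T<0$ unless $\dot T=0$. On the other hand, $\eta\wedge\dot T=0$ with $\eta\neq0$ forces $\dot T\cdot\dot T=0$.

Suppose that $\zeta\in C^{0,\mu}$ with $1/4\leq\mu\leq1$. The quotients $|p|^{-\mu}(\zeta(\cdot+p)-\zeta)$ are bounded, and for small $p$ they solve linear elliptic systems in divergence form with $C^{1/4}$ coefficients. The Schauder estimates bound them in $C^{1/4}$ on a smaller ball. Finitely many applications of \cite[Lemma 5.6]{CC} give $\zeta\in C^{1,1/4}$. Differentiating the system then gives all higher estimates.
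\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) and uniqueness follow from Theorem \ref{second} and Corollary \ref{besov}, after decreasing $\alpha$.

For (3), choose a uniform $K=K(\ve)$ with $\mathrm{Vol}\{|T|>K\}\leq\ve/2$. By \eqref{bes}, there is a uniform $r=r(\ve)\leq r_K'$ such that $\fint_{B_r(x)}|T-T(x)|\leq|\log r|^{-7}$ outside a set of volume $\ve/2$. Let $U_\ve$ be the union of the balls $B_{r/4}(x)$ over the points $x$ that lie in neither exceptional set. Proposition \ref{epsreg} gives the estimates on $U_\ve$.

For (2), let $Z$ be the complement of the largest open set on which $T$ is smooth. Off $Z$, the form $T$ is positive definite because $T\cdot T=f^2$. For each small $r=2^{-j}$, cover $M$ by balls of radius $r$ whose doubles have bounded overlap. Call a ball bad if the mean oscillation of $T$ on its double exceeds $r^{\gamma/2}$. By \eqref{bes}, there are at most $Cr^{\gamma/2-4}$ bad balls. So the points that lie in bad balls for infinitely many $j$ form a set of Hausdorff dimension at most $4-\gamma/2$.

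At any other point $x$, the mean oscillation of $T$ on $B_r(x)$ is $O(r^{\gamma/2})$. The averages of $T$ over these balls therefore converge, and in particular they are bounded. Proposition \ref{epsreg} shows that $x\notin Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Combine Proposition \ref{sub} with Theorem \ref{main}.
\end{proof}

\section{Almost K\"ahler Structures near a K\"ahler Surface}\label{s6}

Let $T$ be a smooth solution of \eqref{cy}, and let $\varphi$ solve $T\cdot dd^c\varphi=f^2-u$. We use three known results, stated in our notation.
\begin{enumerate}
\item[(a)] All $C^k$ norms of $T$ are bounded in terms of uniform constants and the oscillation of $\varphi$ \cite[Theorem 1]{We}.
\item[(b)] One has $T\cdot dd^c\log u\geq-C_2u-C$. Here $C$ is uniform, and $C_2\geq0$ depends only on bounds for the curvature of the canonical connection of $g$ and for the Nijenhuis tensor. This is the computation in \cite[\S3]{TWY}, where $f$ enters only through the term $u^{-1}\Delta\log f$.
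\item[(c)] If $b^+(M)=1$, then smooth solvability of \eqref{cy} is an open condition along smooth paths of normalized functions $f$ (\cite[Proposition 1]{Don}, \cite[\S6]{We}).
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{near}]
Write $\omega-T=d(d^cw+b)$, where
\[
w=2\int_0^\infty(e^{-\tau\Delta}u-1)\,d\tau,\qquad b=2\int_0^\infty(e^{-\tau\Delta}d^cu-d^ce^{-\tau\Delta}u)\,d\tau .
\]
By Theorem \ref{second} and \eqref{lam}, $w$ is uniformly bounded.

We claim that $\sup|b|$ is as small as we wish, independently of $f$, if $\mathcal U$ is small. By \eqref{bmain} and \eqref{cancel}, the range $\tau\leq\tau_0$ contributes at most $C(\sup|\nabla\omega|+\sqrt{\tau_0})$. This bound uses only $\theta\leq C$ and $\tau\mathcal M_\tau T\leq C$. So its constant is independent of $f$ and locally uniform in $(J,g)$.

The range $\tau\geq\tau_0$ contributes a smoothing operator applied to $u$, and $\int u=\mathrm{Vol}(M)$. The kernel of this operator depends continuously on $(J,g)$, since $\dim\ker\Delta$ is constant. It vanishes at a K\"ahler structure. Choosing first $\tau_0$ and then $\mathcal U$ proves the claim.

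Put $F=\log u+(C_2+1)w$ and $\beta=(C_2+1)b$. By (b), $T\cdot d(d^cF+\beta)\geq u-C$. By the claim, we can fix $\mathcal U$ so that $|\beta|_T^2\leq u/2$ for every $f$. Then \eqref{stokes} with $\chi(F)=e^{4F}$ gives
\[
\int e^{4F}(u-C)\leq\int e^{4F}|\beta|_T^2\leq\frac12\int e^{4F}u .
\]
Since $w$ is bounded, $\int u^5\leq C\int u^4$. Hence $\|u\|_{L^5}\leq C$.

Normalize $\varphi$ to have median $0$. For $k\geq0$ put $v=(\pm\varphi-k)_+$ and $V_k=\mathrm{Vol}\{v>0\}$. The smallest eigenvalue of $T$ is at least $f^2/(2u)$, so $|dv|^2\leq Cu|dv|_T^2$. The Sobolev and H\"older inequalities and the equation for $\varphi$ give
\[
\|v\|_{L^{20/7}}^2\leq C\|dv\|_{L^{5/3}}^2\leq C\int|dv|_T^2\leq C\int uv\leq C\|v\|_{L^{20/7}}V_k^{9/20}.
\]
Thus $(l-k)V_l^{7/20}\leq CV_k^{9/20}$ for $l>k$, and De Giorgi's iteration bounds $|\varphi|$ uniformly. The $C^k$ estimates follow from (a).

If $b^+(M)=1$, we apply the continuity method to the normalized multiples of $f^t$, $0\leq t\leq1$, starting from $T=\omega$. Openness is (c), and closedness follows from the estimates just proved.
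\end{proof}

\begin{thebibliography}{99}

\bibitem{BGV} N. Berline, E. Getzler and M. Vergne, \emph{Heat Kernels and Dirac Operators}, Springer, 1992.

\bibitem{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully Nonlinear Elliptic Equations}, Amer. Math. Soc., 1995.

\bibitem{CTW} J. Chu, V. Tosatti and B. Weinkove, \emph{The Monge--Amp\`ere equation for non-integrable almost complex structures}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem{Dem} J.-P. Demailly, \emph{Regularization of closed positive currents of type $(1,1)$ by the flow of a Chern connection}, Aspects Math. E26, Vieweg, 1994.

\bibitem{DDG} J.-P. Demailly, S. Dinew, V. Guedj, H. H. Pham, S. Ko{\l}odziej and A. Zeriahi, \emph{H\"older continuous solutions to Monge--Amp\`ere equations}, J. Eur. Math. Soc. \textbf{16} (2014).

\bibitem{Don} S. K. Donaldson, \emph{Two-forms on four-manifolds and elliptic equations}, in Inspired by S. S. Chern, World Scientific, 2006.

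\bibitem{Ev} L. C. Evans, \emph{Quasiconvexity and partial regularity in the calculus of variations}, Arch. Rational Mech. Anal. \textbf{95} (1986).

\bibitem{FGZ} K. Feng, H. Ge and T. Zheng, \emph{The Dirichlet problem of fully nonlinear equations on Hermitian manifolds}, arXiv preprint, 2019.

\bibitem{FLSV} A. Fino, Y. Y. Li, S. Salamon and L. Vezzoni, \emph{The Calabi--Yau equation on 4-manifolds over 2-tori}, Trans. Amer. Math. Soc. \textbf{365} (2013).

\bibitem{GP} B. Guo and D. H. Phong, \emph{On $L^\infty$ estimates for fully non-linear partial differential equations}, Ann. of Math. \textbf{200} (2024).

\bibitem{HL} R. Harvey and H. B. Lawson, \emph{An intrinsic characterization of K\"ahler manifolds}, Invent. Math. \textbf{74} (1983).

\bibitem{Kis} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. \textbf{49} (1978).

\bibitem{NT} L. Ni and L.-F. Tam, \emph{Plurisubharmonic functions and the K\"ahler--Ricci flow}, Amer. J. Math. \textbf{125} (2003).

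\bibitem{OAI} OpenAI, \emph{Taming implies compatibility on four-manifolds}, preprint, 2026, github.com/openai/math.

\bibitem{Su} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976).

\bibitem{STW} G. Sz\'ekelyhidi, V. Tosatti and B. Weinkove, \emph{Gauduchon metrics with prescribed volume form}, Acta Math. \textbf{219} (2017).

\bibitem{TW10} V. Tosatti and B. Weinkove, \emph{The complex Monge--Amp\`ere equation on compact Hermitian manifolds}, J. Amer. Math.	Soc. \textbf{23} (2010).

\bibitem{TWs} V. Tosatti and B. Weinkove, \emph{The Calabi--Yau equation, symplectic forms and almost complex structures}, arXiv:0901.1501.

\bibitem{TWa} V. Tosatti and B. Weinkove, \emph{The Aleksandrov--Bakelman--Pucci estimate and the Calabi--Yau equation}, arXiv:1607.02621.

\bibitem{TWY} V. Tosatti, B. Weinkove and S.-T. Yau, \emph{Taming symplectic forms and the Calabi--Yau equation}, Proc. London Math. Soc. \textbf{97} (2008).

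\bibitem{We} B. Weinkove, \emph{The Calabi--Yau equation on almost-K\"ahler four-manifolds}, J. Differential Geom. \textbf{76} (2007).

\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978).

\end{thebibliography}
\end{document}
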